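\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathscr P}
\newcommand{\oR}{\mathsf R}
\newcommand{\oK}{\mathsf K}
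\newcommand{\oT}{\mathsf T}
\newcommand{\oA}{\mathsf A}
\newcommand{\oN}{\mathsf N}
\newcommand{\oV}{\mathsf V}
\newcommand{\bI}{\mathbf I}
\newcommand{\be}{\mathbf e}
\newcommand{\dg}{\dot\gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Uniqueness of Parisi measures]{Uniqueness of Parisi measures for convex vector spin glasses without perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The limit free energy of a convex vector spin glass is given by the Parisi formula, an optimization problem over matrix-valued paths. Chen and Issa showed that the optimizer is unique after the model has been enriched by a random field encoded by a strictly increasing path. Their theorem does not cover the original model.

We prove uniqueness for every integrable enrichment, including the zero path, for every compactly supported spin distribution, and at every positive temperature. The covariance function $\xi$ need only be strictly convex on positive semi-definite matrices. If it is merely convex, the optimizer is unique after composition with $\nabla\xi$. The same conclusions hold when the self-overlap is prescribed. We also show that the limit free energy has a H\"older continuous gradient on the whole cone of paths. The proof combines a formula for the second variation of the Parisi functional with a Perron--Frobenius argument.
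\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble}

Fix an integer $D\ge1$ and a probability measure $P_1$ on the closed unit ball of $\R^D$. Let $H_N$ be a centered Gaussian process on $\R^{D\times N}$ such that
\[
\E H_N(\sigma)H_N(\tau)=N\xi\Big(\frac{\sigma\tau^*}{N}\Big),
\]
where $\xi$ is given by an absolutely convergent power series. The free energy at $t\ge0$ is
\[
\bar F_N(t,0)=-\frac1N\E\log\int\exp\Big(\sqrt{2t}H_N(\sigma)-Nt\xi\Big(\frac{\sigma\sigma^*}N\Big)\Big)\dd P_1^{\otimes N}(\sigma).
\]

We write $S^D\supset S^D_+\supset S^D_{++}$ for the symmetric, positive semi-definite and positive definite matrices. They carry the Frobenius product $a\cdot b$, its norm $|a|$, and the order induced by $S^D_+$. Derivatives of $\xi$ are taken within $S^D$. As in \cite[Section~1.2]{CI}, we use the following consequence of the covariance structure:
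\begin{equation}\label{e.mono}
a\ge b\ge0\quad\Longrightarrow\quad\nabla\xi(a)\ge\nabla\xi(b)\ge0.
\end{equation}
\emph{In the whole paper, $\xi$ is convex on $S^D_+$.}

Let $\cQ$ be the cone of nondecreasing c\`adl\`ag paths $q:[0,1)\to S^D_+$. Set $\cQ_r=\cQ\cap L^r$ and
\[
\cM=\{p\in\cQ:\ |p|_{L^\infty}\le1\}.
\]
We denote the $L^2$ product by $\la\cdot,\cdot\ra$, and abbreviate $\int_0^1\xi(p(u))\dd u$ to $\int\xi(p)$. Each $q\in\cQ_1$ encodes an ultrametric Gaussian external field. Adding this field to the Hamiltonian defines the enriched free energy $\bar F_N(t,q)$; see \cite[Section~2]{CI}. We will only need the one-body function $\psi=\bar F_1(0,\cdot)$, which is described in Section~\ref{s.def}. With $\theta(a)=a\cdot\nabla\xi(a)-\xi(a)$, put
\begin{equation}\label{e.parisi}
\sP_{t,q}(p)=\psi\big(q+t\nabla\xi(p)\big)-t\int\theta(p),\qquad f(t,q)=\sup_{p\in\cM}\sP_{t,q}(p).
\end{equation}

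\begin{theorem}[Parisi formula {\cite[Proposition~8.1]{CM}}]
For all $t\ge0$ and $q\in\cQ_2$, we have $\lim_{N\to\infty}\bar F_N(t,q)=f(t,q)$.
\end{theorem}

This extends to $q\in\cQ_1$, because $\bar F_N(t,\cdot)$ and $f(t,\cdot)$ are $1$-Lipschitz in $L^1$.

\begin{definition}[Parisi measures]
Following \cite{CI}, we call a maximizer of $\sP_{t,q}$ over $\cM$ a \emph{Parisi measure} at $(t,q)$.
\end{definition}

For scalar spins, uniqueness of the Parisi measure was proved by Talagrand \cite{T} for generic models, and by Auffinger and Chen \cite{AC} in general. The latter proof shows that the Parisi functional is strictly concave in the law of $p(U)$, with $U$ uniform on $[0,1)$. When $D>1$, these laws do not form a convex set. Chen, Issa and Mourrat \cite{CIM1,CIM2} overcame this difficulty for multi-species models. There $\psi$ is a sum of scalar functionals, and so extends to a concave function of arbitrary laws.

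General vector spins have no such decomposition, and the known results are partial. Chen \cite{C1} extended the argument of \cite{AC} to paths running along one fixed curve of matrices. For Potts and other permutation-invariant models, symmetric optimizers exist, and in some cases they are unique among symmetric paths \cite{BS,C2,I}. The closest result to ours is that of Chen and Issa \cite{CI}. They prove uniqueness for $t>0$ when $\xi$ is strictly convex and superlinear on $S^D_+$ and $q\in\cQ_{\infty,\uparrow}$. The last condition means that $q$ is bounded, that $q(0)=0$, and that for some $c>0$ every increment $q(v)-q(u)$ with $u<v$ is at least $c(v-u)\Id$ and has condition number at most $1/c$. In particular, it excludes the original model $q=0$.

\subsection{Main results}

Our first theorem removes the restriction on $q$, as well as the superlinearity assumption.

\begin{theorem}[Uniqueness of Parisi measures]\label{t.main}
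For every $t\ge0$ and $q\in\cQ_1$, there is a unique $p_{t,q}\in\cM$ such that
\begin{equation}\label{e.dir}
\lim_{\eps\downarrow0}\frac{f(t,q+\eps g)-f(t,q)}\eps=\la p_{t,q},g\ra,\qquad\forall g\in\cQ_\infty.
\end{equation}
If $t>0$, a path $r\in\cM$ is a Parisi measure at $(t,q)$ if and only if $\nabla\xi(r)=\nabla\xi(p_{t,q})$.

In particular, if $\xi$ is strictly convex on $S^D_+$, there is exactly one Parisi measure at every $(t,q)\in(0,\infty)\times\cQ_1$, including at $q=0$.
\end{theorem}

Since $\sP_{t,q}(r)$ depends on $r$ only through $\nabla\xi(r)$, no stronger form of uniqueness is possible for general convex $\xi$.

Differentiability of $f$ was known on $(0,\infty)\times\cQ_{\infty,\uparrow}$ \cite{CM,CI}. We obtain it on the whole cone, with a uniform modulus.

\begin{theorem}[Regularity of the free energy]\label{t.reg}
For every $t_0>0$ there is $C<\infty$, depending only on $D$, $\xi$ and $t_0$, such that for all $t,t'\in[0,t_0]$ and $q,q'\in\cQ_1$,
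\begin{equation}\label{e.holder}
|p_{t,q}-p_{t',q'}|_{L^2}\le C\big(|t-t'|+|q-q'|_{L^1}\big)^{1/14}.
\end{equation}
The function $f$ is Fr\'echet differentiable at every point of $\R_+\times\cQ_2$, relative to this set, with $\nabla_qf(t,q)=p_{t,q}$ and $\partial_tf(t,q)=\int\xi(p_{t,q})$.
\end{theorem}

The Parisi formula for vector spins was first written with a prescribed self-overlap $\sigma\sigma^*/N\approx z$ \cite{P2,P3}. To treat that version, let $\psi(q;\lambda)$ be defined as $\psi(q)$, with $\mathrm dP_1(\sigma)$ replaced by $e^{\lambda\cdot\sigma\sigma^*}\mathrm dP_1(\sigma)$, and set
\[
\psi_z(q)=\sup_{\lambda\in S^D}\{\psi(q;\lambda)+\lambda\cdot z\}.
\]
The number $\psi_z(0)$ is the Cram\'er rate function of the self-overlap at $z$. If it is infinite, then $\psi_z$ is identically infinite.

\begin{theorem}[Prescribed self-overlap]\label{t.constr}
Let $z\in S^D_+$ satisfy $\psi_z(0)<\infty$. Theorems~\ref{t.main} and~\ref{t.reg} remain true when $\psi$ is replaced by $\psi_z$ in \eqref{e.parisi}, with a constant $C$ independent of $z$. In this case, $p_{t,q}(u)\le z$ for all $u$.
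\end{theorem}

\begin{remark}[Panchenko's formula]
After minimization over the Lagrange multiplier, the functional in \cite[Theorem~1]{P3} is $\frac12\xi(z)-\sP_{1/2,0}(p)$, with $\psi_z$ in place of $\psi$. It is minimized over paths $p\le z$. For strictly convex $\xi$, Theorem~\ref{t.constr} shows that the minimizing path is unique whenever the minimum is finite. The remaining optimization over $z$ can have several solutions, as happens when color symmetry breaks in the Potts model \cite{M}.
\end{remark}

\begin{remark}[Symmetries]
Let $O$ be an orthogonal matrix that preserves $P_1$ and satisfies $\xi(OaO^*)=\xi(a)$ on $S^D$. In the constrained case, assume also that $OzO^*=z$. Then $f(t,OqO^*)=f(t,q)$, so \eqref{e.dir} gives $Op_{t,0}O^*=p_{t,0}$. For the Potts model, $P_1$ is uniform on the canonical basis and $\xi(a)=|a|^2$. The color-symmetric optimizers found in \cite{BS,C2} are therefore the only optimizers among all matrix-valued paths.
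\end{remark}

\begin{remark}[Scope]
These results concern the variational problem. We do not assert that the overlap converges in law to $p_{t,0}(U)$ at $q=0$; spin-flip symmetry can already prevent this when $D=1$. We also do not claim that the exponent in \eqref{e.holder} is optimal.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{s.def} recalls the Parisi PDE. In Section~\ref{s.hess}, we write the Hessian of $\psi$ as $\oR-\oK$. The operator $\oR$ preserves the matrix order, while $\oK$ is positive semi-definite and satisfies a weak coercivity bound. In Section~\ref{s.reg}, we discretize the paths and insert a moving average in the nonlinearity. At every critical point of the resulting problem, the increments of the path provide a positive supersolution for the part of the linearized equation involving $\oR$. This forces the critical point to be nondegenerate, hence unique. The coercivity of $\oK$ then gives a H\"older estimate that does not depend on the discretization. We pass to the limit in Section~\ref{s.unique}. Sections~\ref{s.frechet} and~\ref{s.crit} treat Fr\'echet differentiability and the critical point representation of \cite{CM}.

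Several ideas come from earlier work. The operator $\oR$ is the replicon operator of de Almeida and Thouless \cite{AT}. For the diffusion associated with the Parisi PDE and its It\^o identities, which relate $\oR$ to the increments of the overlap, see \cite{AC0,C1,CM2}. The positivity of $\oK$ is an infinitesimal matrix analogue of the concavity in \cite{AC}. Deducing stability from a positive supersolution is a classical Perron--Frobenius argument. The moving average with frozen boundary values is akin to spatial coupling in coding theory \cite{KRU}. The integration along straight lines in \eqref{e.gapn} is the one used in \cite[Section~3]{CI}.

\section{Definition of the initial condition}\label{s.def}

From now on, $\sigma\in\R^D$ is a single spin. We identify $\cH_n=(S^D)^n$ with the subspace of $L^2$ made of the paths $\sum_{k=1}^n\kappa_k\mathbf 1_{[(k-1)/n,k/n)}$. Gradients and Hessians on $\cH_n$ refer to the product $\la\kappa,\pi\ra=\frac1n\sum_k\kappa_k\cdot\pi_k$. Inequalities between elements of $\cH_n$ are componentwise. With the convention $q_0=0$, let
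\[
\cO_n=\{q\in\cH_n:\ q_k-q_{k-1}\in S^D_{++}\text{ for }1\le k\le n\},\qquad\cM_n=\cM\cap\cH_n.
\]

Fix $q\in\cO_n$ and $\lambda\in S^D$. Let $\gamma$ and $\zeta$ be the continuous functions on $[0,2n]$, affine between consecutive integers, such that $\gamma(0)=0$, $\zeta(0)=0$ and
\[
\gamma(2k-1)=\gamma(2k)=q_k,\qquad\zeta(2k-1)=\frac{k-1}n,\qquad\zeta(2k)=\frac kn\qquad(1\le k\le n).
\]
Thus $\gamma$ and $\zeta$ move in turn. Let $\Phi$ solve the Parisi PDE on $[0,2n]\times\R^D$,
\begin{equation}\label{e.pde}
\begin{gathered}
\partial_s\Phi+\dg\cdot\nabla^2\Phi+\zeta\,\nabla\Phi\cdot\dg\nabla\Phi=0,\\
\Phi(2n,x)=\log\int e^{x\cdot\sigma+(\lambda-q_n)\cdot\sigma\sigma^*}\dd P_1(\sigma).
\end{gathered}
\end{equation}
The solution is explicit. Where $\gamma$ is constant, $\Phi$ does not depend on $s$. Where $\zeta$ is constant, $e^{\zeta\Phi}$ evolves by Gaussian convolution, or $\Phi$ does if $\zeta=0$. In particular, $\Phi$ is smooth in $(x,q,\lambda)$ and piecewise smooth in $s$. Its derivatives of positive order are bounded, locally uniformly in $(q,\lambda)$. This justifies all uses of It\^o's formula below.

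The usual recursion for Poisson--Dirichlet cascades \cite[Section~2.3]{P1} gives
\[
\psi(q;\lambda)=-\Phi(0,0),\qquad\psi(q)=\psi(q;0).
\]
The function $\psi(\cdot;\lambda)$ is $1$-Lipschitz in $L^1$, by \cite[Proposition~3.1]{CM} applied to the normalized tilt of $P_1$. It is therefore determined on $\cQ_1$ by these values.

Let $B$ be a Brownian motion in $\R^D$, let $\E_s$ denote conditional expectation at time $s$, and define
\[
\mathrm dX_s=2\zeta\dg\nabla\Phi(s,X_s)\dd s+\sqrt{2\dg}\dd B_s,\qquad X_0=0.
\]
The space-time generator of $X$ is $\cL=\partial_s+\dg\cdot\nabla^2+2\zeta\nabla\Phi\cdot\dg\nabla$. For a scalar function $h$, we have
\begin{equation}\label{e.comm}
\begin{aligned}
\cL\nabla h&=\nabla\cL h-2\zeta\nabla^2\Phi\,\dg\nabla h,\\
\cL\nabla^2h&=\nabla^2\cL h-2\zeta\big(\nabla^2\Phi\,\dg\nabla^2h+\nabla^2h\,\dg\nabla^2\Phi+\nabla^3\Phi[\dg\nabla h]\big),
\end{aligned}
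\end{equation}
where $\nabla^3\Phi[v]=\sum_iv_i\partial_i\nabla^2\Phi$. In stochastic expressions, functions are evaluated at $(s,X_s)$, and integrals in $\mathrm ds$ or $\mathrm d\zeta$ without bounds are over $[0,2n]$. Set
\[
m_s=\nabla\Phi(s,X_s),\qquad\chi_s=\nabla^2\Phi(s,X_s).
\]
Both processes are constant on each $[2k-1,2k]$. Let $\nu$ be the probability measure proportional to $e^{X_{2n}\cdot\sigma+(\lambda-q_n)\cdot\sigma\sigma^*}\mathrm dP_1(\sigma)$. Its mean is $m_{2n}$ and its covariance is $\chi_{2n}$.

\begin{lemma}\label{l.basic}
The process $m$ is a martingale, and $\chi$ is a supermartingale for the matrix order. Moreover, $\chi_s\ge0$, $\tr\chi_s+|m_s|^2\le1$, and
\begin{equation}\label{e.bmo}
\E_s\int_s^{2n}|\chi\dg^{1/2}|^2\le\frac12,\qquad\E_s\int_s^{2n}|\nabla^3\Phi\,\dg^{1/2}|^2\le\frac32,
\end{equation}
where $|\nabla^3\Phi\,\dg^{1/2}|$ is the Hilbert--Schmidt norm of $v\mapsto\nabla^3\Phi[\dg^{1/2}v]$.
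\end{lemma}

\begin{proof}
Differentiating \eqref{e.pde} gives $\cL\nabla\Phi=0$. With \eqref{e.comm}, this yields
\begin{equation}\label{e.ito}
\mathrm dm=\chi\sqrt{2\dg}\dd B,\qquad\mathrm d\chi=-2\zeta\chi\dg\chi\dd s+\nabla^3\Phi[\sqrt{2\dg}\dd B].
\end{equation}
So $\chi$ is a supermartingale whose terminal value lies in $S^D_+$. Since $\zeta\le1$, the process $\chi+mm^*$ is a submartingale, and its terminal value has trace at most $1$. The two bounds in \eqref{e.bmo} follow from It\^o's formula for $|m|^2$ and then for $|\chi|^2$.
\end{proof}

Define $p,d\in\cH_n$, a matrix $\Sigma$, and an operator $\oR$ on $\cH_n$ by
\begin{equation}\label{e.objects}
\begin{gathered}
p_k=\E[m_{2k}m_{2k}^*],\qquad d_k=p_{k+1}-p_k\quad(k<n),\qquad d_n=\Id-p_n,\\
\Sigma=\E\int\sigma\sigma^*\dd\nu,\qquad(\oR\kappa)_k=2\E[\chi_{2k}\kappa_k\chi_{2k}].
\end{gathered}
\end{equation}
Then $p\in\cM_n$ and $p_n\le\Sigma\le\Id$. The operator $\oR$ is self-adjoint, positive semi-definite and order-preserving, and $|(\oR\kappa)_k|\le2|\kappa_k|$.

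We call $w\in(S^D_{++})^n$ a \emph{weight for $q$} if $w_k\le q_{k+1}-q_k$ for $1\le k<n$.

\begin{lemma}\label{l.replicon}
If $w$ is a weight for $q$, then $(\oR w)_k\le d_k+4|w_k|^2\Id$ for $1\le k\le n$.
\end{lemma}

\begin{proof}
Let $k<n$ and $\Delta=q_{k+1}-q_k$. By Girsanov's theorem, the law of $X_{2k+1}$ given $X_{2k}=x$ has density
\[
y\mapsto\exp\Big(\frac kn\big(\Phi(2k+1,y)-\Phi(2k,x)\big)\Big)
\]
with respect to the Gaussian law with mean $x$ and covariance $2\Delta$. The Fisher information of this family in the parameter $x$ is $(2\Delta)^{-1}+\frac kn\nabla^2\Phi(2k,x)$. At $x=X_{2k}$, this is at most $(2w_k)^{-1}+\Id$. The statistic $\nabla\Phi(2k+1,\cdot)$ has mean $\nabla\Phi(2k,x)$. The Cram\'er--Rao inequality therefore gives
\[
d_k\ge\E\big[\chi_{2k}\big((2w_k)^{-1}+\Id\big)^{-1}\chi_{2k}\big]\ge\E\big[\chi_{2k}(2w_k-4w_k^2)\chi_{2k}\big].
\]
The same bound holds for $k=n$, since $d_n\ge\E\chi_{2n}\ge\E\chi_{2n}^2$. We conclude using $0\le\chi_{2k}\le\Id$.
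\end{proof}

\section{Second variation of the initial condition}\label{s.hess}

We keep $q\in\cO_n$ and $\lambda$ fixed, and perturb them to $q+\eps\kappa$ and $\lambda+\eps\mu$, where $\kappa\in\cH_n$ and $\mu\in S^D$. Let $\kappa(s)$ be obtained from $\kappa$ as $\gamma(s)$ is from $q$. Define
\[
\oV=\partial_\eps+\kappa(s)\cdot\nabla^2,\qquad a=\oV\Phi+\zeta\nabla\Phi\cdot\kappa\nabla\Phi,\qquad\hat a=\oV a+2\zeta\nabla\Phi\cdot\kappa\nabla a.
\]
After differentiation, everything is evaluated at $\eps=0$. Put
\[
Z_s=\int_0^s\kappa m\dd\zeta,\qquad Y_s=\nabla a(s,X_s)-2\chi_sZ_s.
\]
These processes depend linearly on $(\kappa,\mu)$. Hence
\begin{equation}\label{e.K}
K(\kappa,\mu)=\E\Var_\nu\big(\mu\cdot\sigma\sigma^*-2Z_{2n}\cdot\sigma\big)+2\E\int\zeta|\dg^{1/2}Y|^2\dd s
\end{equation}
is a nonnegative quadratic form.

\begin{proposition}[Second variation]\label{p.hess}
At $\eps=0$, we have
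\begin{align*}
\partial_\eps\psi(q+\eps\kappa;\lambda+\eps\mu)&=\la p,\kappa\ra-\mu\cdot\Sigma,\\
\partial_\eps^2\psi(q+\eps\kappa;\lambda+\eps\mu)&=\la\kappa,\oR\kappa\ra-K(\kappa,\mu).
\end{align*}
Moreover, $K(\kappa,0)\le13|\kappa|_{L^1}^2$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{e.La}
\cL a=\dot\zeta\,m\cdot\kappa m,\qquad\cL\hat a=\dot\zeta\big(2\tr(\kappa\chi\kappa\chi)+4\kappa m\cdot\nabla a\big)-2\zeta|\dg^{1/2}\nabla a|^2.
\end{equation}
In this step, $m$ and $\chi$ stand for the functions $\nabla\Phi$ and $\nabla^2\Phi$.

Consider an interval on which $\zeta$ is constant. The operator $\oV$ commutes with the heat operator $\partial_s+(\dg+\eps\dot\kappa)\cdot\nabla^2$. If $\zeta>0$, this heat operator annihilates $e^{\zeta\Phi}$, and therefore also
\begin{equation}\label{e.V}
\oV e^{\zeta\Phi}=\zeta ae^{\zeta\Phi}\qquad\text{and}\qquad\oV^2e^{\zeta\Phi}=\zeta(\hat a+\zeta a^2)e^{\zeta\Phi}.
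\end{equation}
It follows that $\cL a=0$ and $\cL(\hat a+\zeta a^2)=0$, which is \eqref{e.La}. If $\zeta=0$, we apply the commutation to $\Phi$ itself.

On the other intervals, $\Phi$ and $\kappa$ do not depend on $s$, and $\cL$ acts on $a$ and $\hat a$ as $\dot\zeta\partial_\zeta$. We have $\partial_\zeta a=m\cdot\kappa m$ and
\[
\partial_\zeta\hat a=\oV(m\cdot\kappa m)+2\kappa m\cdot\nabla a+4\zeta\kappa m\cdot\chi\kappa m.
\]
Substituting $\oV(m\cdot\kappa m)=2\kappa m\cdot\oV m+2\tr(\kappa\chi\kappa\chi)$ and $\oV m=\nabla a-2\zeta\chi\kappa m$ gives \eqref{e.La}.

\emph{Step 2.} We integrate along $X$. The functions $a$ and $\hat a$ are continuous in $s$. At $s=0$, they equal $\partial_\eps\Phi$ and $\partial_\eps^2\Phi$. At $s=2n$, the operator $\oV$ multiplies the integrand in \eqref{e.pde} by $g=\mu\cdot\sigma\sigma^*$. By \eqref{e.V}, at the point $(2n,X_{2n})$ we thus have
\[
a=\int g\dd\nu,\qquad\nabla a=\Cov_\nu(g,\sigma),\qquad\hat a=\Var_\nu(g).
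\]
It\^o's formula and \eqref{e.La} give the stated first derivative, and
\begin{equation}\label{e.second}
\partial_\eps^2\psi=\la\kappa,\oR\kappa\ra-\E\Var_\nu(g)+4\E\int\kappa m\cdot\nabla a\dd\zeta-2\E\int\zeta|\dg^{1/2}\nabla a|^2\dd s.
\end{equation}
By \eqref{e.comm}, the drift of $\nabla a$ is $2\dot\zeta\chi\kappa m-2\zeta\chi\dg\nabla a$. Combining this with \eqref{e.ito} and $\mathrm dZ=\kappa m\dd\zeta$, we find
\begin{multline*}
4\E\big[Z\cdot\nabla a-Z\cdot\chi Z\big]_{s=2n}\\
=4\E\int\kappa m\cdot\nabla a\dd\zeta+2\E\int\zeta\big(|\dg^{1/2}Y|^2-|\dg^{1/2}\nabla a|^2\big)\dd s.
\end{multline*}
The left side equals $\E\Var_\nu(g)-\E\Var_\nu(g-2Z_{2n}\cdot\sigma)$. Inserting this in \eqref{e.second} gives the stated second derivative.

\emph{Step 3.} Suppose that $\mu=0$. The martingale $a(s,X_s)-\int_0^sm\cdot\kappa m\dd\zeta$ has terminal value bounded by $|\kappa|_{L^1}$, so $2\E\int|\dg^{1/2}\nabla a|^2\dd s\le|\kappa|_{L^1}^2$. Also $|Z|\le|\kappa|_{L^1}$. By \eqref{e.bmo}, the two terms in \eqref{e.K} are then at most $4|\kappa|_{L^1}^2$ and $(1+2)^2|\kappa|_{L^1}^2$.
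\end{proof}

The next estimate shows that $\oR\kappa$ is weakly small when $K$ is small. We use the norm
\[
|\pi|_*=\sup_{u\in[0,1]}\Big|\int_u^1\pi(v)\dd v\Big|.
\]
The total variation of $g\in\cQ_\infty$, counting the initial jump $g(0)$, is at most $\sup_u\tr g(u)$. Integration by parts therefore gives
\begin{equation}\label{e.ibp}
|\la\pi,g\ra|\le\sqrt D\,|\pi|_*|g|_{L^\infty},\qquad\forall g\in\cQ_\infty.
\end{equation}

\begin{proposition}[Weak coercivity]\label{p.coercive}
Let $w$ be a weight for $q$ with $\sum_k|w_k|\le W$ and $\max_k|w_k|\le\omega$. Set
\[
\cN=\frac1{n^2}\sum_{k=1}^n\big|w_k^{-1/4}\kappa_kw_k^{-1/4}\big|^2.
\]
Then $|\kappa|_{L^1}^2\le W\cN$. Moreover, there is a constant $C_W$, depending only on $W$, such that for every $\mu\in S^D$,
\[
|\oR\kappa|_*^2\le C_W\big(\cN^{2/3}K(\kappa,\mu)^{1/3}+\omega\cN\big).
\]
\end{proposition}

\begin{proof}
We have $|\kappa_k|\le|w_k|^{1/2}|w_k^{-1/4}\kappa_kw_k^{-1/4}|$. This gives the first claim, and also
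\begin{equation}\label{e.disc}
\frac1{n^2}\sum_k|\kappa_k|^2\le\omega\cN.
\end{equation}
Write $K=K(\kappa,\mu)$, and use $\lesssim$ for inequalities up to a constant depending only on $W$. Introduce the symmetric matrices
\[
G_s=\nabla^2a-2\nabla^3\Phi[Z_s],\qquad\Gamma_s=\E_s\int_s^{2n}\chi\kappa\chi\dd\zeta.
\]
Since $|\oR\kappa|_*=2\max_k|\E\Gamma_{2k}|$, it suffices to bound $\rho=\max_{0\le k\le n}\E|\Gamma_{2k}|^2$.

Apply \eqref{e.comm} to $h=a-2Z\cdot\nabla\Phi$ with $Z$ frozen. By \eqref{e.La}, the function $\cL h$ has gradient $2\dot\zeta\chi\kappa m$ and Hessian $2\dot\zeta(\chi\kappa\chi+\nabla^3\Phi[\kappa m])$. Adding the contribution of $\mathrm dZ=\kappa m\dd\zeta$, we obtain
\begin{align}
\mathrm dY&=-2\zeta\chi\dg Y\dd s+G\sqrt{2\dg}\dd B,\label{e.Y}\\
\mathrm dG&=2\chi\kappa\chi\dd\zeta-2\zeta\big(\chi\dg G+G\dg\chi+\nabla^3\Phi[\dg Y]\big)\dd s+\mathrm d(\text{martingale}).\label{e.G}
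\end{align}
The terminal values $Y_{2n}$ and $G_{2n}$ are the covariances under $\nu$ of $\mu\cdot\sigma\sigma^*-2Z_{2n}\cdot\sigma$ with $\sigma-m_{2n}$ and with $(\sigma-m_{2n})(\sigma-m_{2n})^*$, respectively. Thus
\begin{equation}\label{e.terminal}
\E|Y_{2n}|^2+\E|G_{2n}|^2\lesssim K.
\end{equation}

\emph{Step 1.} We show that $I:=\E\int|G\dg^{1/2}|^2\dd s\lesssim K$. Set
\[
J=\E\int\zeta|Y\cdot\chi\dg Y|\dd s,\qquad U_s=\sup_{s'\le s}|Y_{s'}|^2,\qquad M=\E U_{2n}.
\]
The numbers $I$, $J$ and $M$ are finite. It\^o's formula for $|Y|^2$ on $[s,2n]$, together with \eqref{e.Y} and \eqref{e.terminal}, gives $I\lesssim K+J$. With the Burkholder--Davis--Gundy inequality, it also gives $M\lesssim K+J+\sqrt{MI}$. Hence $I+M\lesssim K+J$.

The process $U$ is adapted and nondecreasing. Integrating by parts and using \eqref{e.bmo}, we get $\E\int U|\chi\dg^{1/2}|^2\dd s\le M/2$. By the Cauchy--Schwarz inequality and \eqref{e.K}, it follows that $J\le\sqrt{KM}$. Therefore $I+M\lesssim K$.

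\emph{Step 2.} We show that
\begin{equation}\label{e.Gw}
\sum_{k=1}^n\E|\Gamma_{2k}w_k^{1/2}|^2\lesssim K.
\end{equation}
By \eqref{e.G},
\[
G_s+2\Gamma_s=\E_s\Big[G_{2n}+2\int_s^{2n}\zeta\big(\chi\dg G+G\dg\chi+\nabla^3\Phi[\dg Y]\big)\Big].
\]
The conditional Cauchy--Schwarz inequality, \eqref{e.bmo} and Step~1 give $\E|G_s+2\Gamma_s|^2\lesssim K$ for every $s$. For $k<n$, the process $\Gamma$ is a martingale on $[2k,2k+1]$, and $\dg\ge w_k$ on this interval. So
\[
\E|\Gamma_{2k}w_k^{1/2}|^2\le\int_{2k}^{2k+1}\E|\Gamma_sw_k^{1/2}|^2\dd s\lesssim\int_{2k}^{2k+1}\E|G\dg^{1/2}|^2\dd s+|w_k|K.
\]
Summing over $k<n$ proves \eqref{e.Gw}, since $\Gamma_{2n}=0$.

\emph{Step 3.} We show that
\begin{equation}\label{e.rho}
\rho\le\frac2n\sum_{k=1}^n\E|\tr(\chi_{2k}\Gamma_{2k}\kappa_k)|+\omega\cN.
\end{equation}
For $\delta>0$, consider the following function on $S^D\times S^D_+$:
\[
\phi(\Gamma,\chi)=\tr\big(\Gamma(\chi+\delta\Id)^{-1}\Gamma\big)=\sup_{A\in\R^{D\times D}}\big\{2A\cdot\Gamma-A\cdot(\chi+\delta\Id)A\big\}.
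\]
It is jointly convex, and nonincreasing in $\chi$. We have
\[
\Gamma_{2k-2}=\E_{2k-2}\Big[\Gamma_{2k}+\frac1n\chi_{2k}\kappa_k\chi_{2k}\Big],\qquad\chi_{2k-2}\ge\E_{2k-2}\chi_{2k}.
\]
By Jensen's inequality, the numbers $\phi_k=\E\phi(\Gamma_{2k},\chi_{2k})$ satisfy
\[
\phi_{k-1}\le\phi_k+\frac2n\E\tr\big(\Gamma_{2k}(\chi_{2k}+\delta\Id)^{-1}\chi_{2k}\kappa_k\chi_{2k}\big)+\frac{|\kappa_k|^2}{n^2}.
\]
Also $\phi_n=0$ and $\E|\Gamma_{2k}|^2\le(1+\delta)\phi_k$. As $\chi$ is a positive semi-definite supermartingale, $\chi_{2j}$ vanishes on $\ker\chi_{2k}$ for $j\ge k$, and hence so does $\Gamma_{2k}$. Therefore $\Gamma_{2k}(\chi_{2k}+\delta\Id)^{-1}\chi_{2k}$ converges boundedly to $\Gamma_{2k}$ as $\delta\to0$. Summing over $k$, letting $\delta\to0$ and using \eqref{e.disc}, we obtain \eqref{e.rho}.

\emph{Step 4.} Let $A_k=\chi_{2k}\Gamma_{2k}$. Then
\[
|w_k^{1/4}A_kw_k^{1/4}|^2=(w_k^{1/2}A_k)\cdot(A_kw_k^{1/2})\le|w_k|^{1/2}|\Gamma_{2k}|\,|\Gamma_{2k}w_k^{1/2}|.
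\]
By \eqref{e.Gw} and the Cauchy--Schwarz inequality, $\sum_k\E|w_k^{1/4}A_kw_k^{1/4}|^2\lesssim(\rho K)^{1/2}$. Since
\[
|\tr(A_k\kappa_k)|\le|w_k^{1/4}A_kw_k^{1/4}|\,|w_k^{-1/4}\kappa_kw_k^{-1/4}|,
\]
the bound \eqref{e.rho} yields $\rho\lesssim\cN^{1/2}(\rho K)^{1/4}+\omega\cN$. Young's inequality completes the proof.
\end{proof}

\section{A regularized Parisi formula}\label{s.reg}

We treat the free and constrained problems together. Let $\Lambda=\{0\}$ and $z=0$ in the first case, and $\Lambda=S^D$ in the second. Set
\[
\Psi(q)=\sup_{\lambda\in\Lambda}\{\psi(q;\lambda)+\lambda\cdot z\},\qquad\Psi^n(q)=\sup_{\lambda\in\Lambda}\Big\{\psi(q;\lambda)+\lambda\cdot z-\frac{|\lambda|^2}n\Big\}.
\]
From now on, $\sP$ and $f$ are defined by \eqref{e.parisi} with $\Psi$ in place of $\psi$. The functions $\Psi^n$ and $\Psi$ are finite and $1$-Lipschitz on $\cQ_1$, and $\Psi^n$ increases pointwise to $\Psi$. In the free case, all of them equal $\psi$.

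Let $q\in\cO_n$. By Proposition~\ref{p.hess}, $\psi(q;\cdot)$ is concave. The supremum defining $\Psi^n(q)$ is therefore attained at a unique $\lambda(q)$, which is smooth in $q$ by the implicit function theorem. With the objects of \eqref{e.objects} and \eqref{e.K} evaluated at $(q,\lambda(q))$, we get
\begin{equation}\label{e.Psin}
\begin{gathered}
\nabla\Psi^n(q)=p\in\cM_n,\qquad\nabla^2\Psi^n(q)=\oR-\oK,\\
\la\kappa,\oK\kappa\ra=\min_{\mu\in\Lambda}\Big\{K(\kappa,\mu)+\frac{2|\mu|^2}n\Big\}.
\end{gathered}
\end{equation}
Here $\oK$ is self-adjoint and $0\le\la\kappa,\oK\kappa\ra\le13|\kappa|_{L^1}^2$. The Cauchy--Schwarz inequality for this form gives
\begin{equation}\label{e.Kinf}
|\oK\kappa|_{L^\infty}\le\sqrt{13}\,\la\kappa,\oK\kappa\ra^{1/2}\le13|\kappa|_{L^1}.
\end{equation}

We next regularize the nonlinearity. Let $\ell=\lceil n^{2/3}\rceil$, so that $\ell\ll n\ll\ell^2$. Extend $p\in\cH_n$ to a sequence $(\bar p_k)_{k\in\mathbb Z}$ by setting $\bar p_k=0$ for $k\le0$ and $\bar p_k=\Id$ for $k>n$. Define
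\[
\hat p_j=\frac1\ell\sum_{i=0}^{\ell-1}\bar p_{j-i},\qquad\Xi(p)=\frac1n\sum_{j=1}^{n+\ell-1}\xi(\hat p_j).
\]
Let $\bI,\be\in\cH_n$ be given by $\bI_k=\Id$ and $\be_k=\frac kn\Id$. We fix $t_0>0$ and consider $t\in[0,t_0]$. \emph{The constants $c,C$, and the meaning of ``$n$ large'', depend only on $D$, $\xi$ and $t_0$.}

\begin{lemma}\label{l.Xi}
Let $p\in\cM_n$, let $d$ be defined from $p$ as in \eqref{e.objects}, and let $\oT=t\nabla^2\Xi(p)$.
\begin{enumerate}
\item We have $\nabla\Xi(p)\in\cQ$, and $|\Xi(p)-\int\xi(p)|+|\nabla\Xi(p)-\nabla\xi(p)|_{L^1}\le C\ell/n$.
\item The function $\Xi$ is convex on $\cM_n$. The operator $\oT$ is positive semi-definite and order-preserving, and $\oT\bI\le C\bI$.
\item We have $\sum_k|(\oT d)_k|\le C$ and $\max_k|(\oT d)_k|\le C/\ell$. For $1\le k<n$,
\[
t\nabla\Xi(p)_{k+1}-t\nabla\Xi(p)_k\ge(\oT d)_k-C\ell^{-2}\Id.
\]
\end{enumerate}
\end{lemma}

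\begin{proof}
With $\pi\in\cH_n$ extended by zero, we have
\[
\nabla\Xi(p)_k=\frac1\ell\sum_{j=k}^{k+\ell-1}\nabla\xi(\hat p_j),\qquad(\oT\pi)_k=\frac t{\ell^2}\sum_{j=k}^{k+\ell-1}\sum_{i=0}^{\ell-1}\nabla^2\xi(\hat p_j)\pi_{j-i}.
\]
The sequences $\bar p$ and $\hat p$ are nondecreasing from $0$ to $\Id$, so $\nabla\Xi(p)\in\cQ$ by \eqref{e.mono}. For $k\le j<k+\ell$, we have $|\hat p_j-p_k|\le\tr(\bar p_{k+\ell}-\bar p_{k-\ell})$. The sum of the right side over $k$ is at most $2\ell D$. This proves (1).

For $x\in S^D_+$, the operator $\nabla^2\xi(x)$ on $S^D$ is positive semi-definite, by convexity in the interior of the cone and continuity. It preserves $S^D_+$ by \eqref{e.mono}. This proves (2).

The increments $\bar d_i=\bar p_{i+1}-\bar p_i$ lie in $S^D_+$, sum to $\Id$, and equal $d_i$ for $1\le i\le n$. This gives the first two bounds in (3). Moreover, $\hat p_{j+1}-\hat p_j=\ell^{-1}\sum_{i=0}^{\ell-1}\bar d_{j-i}$ lies between $0$ and $\Id/\ell$. Taylor's formula gives
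\[
\nabla\xi(\hat p_{j+1})-\nabla\xi(\hat p_j)\ge\frac1\ell\sum_{i=0}^{\ell-1}\nabla^2\xi(\hat p_j)\bar d_{j-i}-C\ell^{-2}\Id.
\]
We average over $j$ and discard the contribution of $\bar d_0$, which lies in $S^D_+$.
\end{proof}

The critical point equations of the regularized problem are
\begin{equation}\label{e.fixed}
q'=q+t\nabla\Xi(p),\qquad p=\nabla\Psi^n(q'),\qquad q'\in\cO_n.
\end{equation}
The following estimate holds at \emph{every} solution. The essential point is that $\eta^{-5/6}$ is integrable at $0$.

\begin{proposition}[Linear stability]\label{p.linear}
Let $n$ be large, $\eta\in[n^{-1/4},1]$ and $q\in\eta\be+\cO_n$. Let $(q',p)$ solve \eqref{e.fixed}. If $b,\kappa,\pi\in\cH_n$ satisfy
\[
\kappa=b+t\nabla^2\Xi(p)\pi,\qquad\pi=\nabla^2\Psi^n(q')\kappa,
\]
then
\[
|\kappa|_{L^1}\le C\eta^{-1}|b|_{L^\infty}\qquad\text{and}\qquad|\pi|_*\le C\eta^{-5/6}|b|_{L^\infty}.
\]
\end{proposition}

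\begin{proof}
Write $\nabla^2\Psi^n(q')=\oR-\oK$ as in \eqref{e.Psin}, and let $\oT$ and $d$ be as in Lemma~\ref{l.Xi}.

\emph{Step 1.} We construct a positive supersolution. Set
\[
w=\oT d+\frac\eta{2n}\bI.
\]
We have $\ell^{-2}\le n^{-1/12}\eta/n$. By Lemma~\ref{l.Xi}(3), for large $n$, $w$ is therefore a weight for $q'$, with $\sum_k|w_k|\le C$ and $\max_k|w_k|\le C/\ell$. Define
\[
(\oN\kappa)_k=\frac1nw_k^{-1/2}\kappa_kw_k^{-1/2},\qquad\oA=\oR+c\eta\oN.
\]
The operator $\oA$ is self-adjoint, positive definite and order-preserving. We have $\oN w=\bI/n$, and $\la\kappa,\oN\kappa\ra=\cN$ in the notation of Proposition~\ref{p.coercive}. Lemmas~\ref{l.replicon} and~\ref{l.Xi}(2) give
\[
\oT\oA w\le\oT d+C\Big(\ell^{-2}+\frac{c\eta}n\Big)\bI\le w,
\]
provided that $c>0$ is fixed small enough and $n$ is large.

Consequently, $\oT\oA$ maps the order interval $\{x\in\cH_n:-w\le x\le w\}$ into itself. This set is a bounded neighborhood of $0$, so the spectral radius of $\oT\oA$ is at most $1$. The self-adjoint operator $\oT^{1/2}\oA\oT^{1/2}$ has the same spectrum. Hence
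\begin{equation}\label{e.PF}
\la\oT\pi,\oA\oT\pi\ra\le\la\pi,\oT\pi\ra.
\end{equation}

\emph{Step 2.} We derive an energy estimate. Substitute $\oT\pi=\kappa-b$ and $\pi=(\oR-\oK)\kappa$ in \eqref{e.PF}, and discard $\la b,\oA b\ra\ge0$. This gives
\[
c\eta\cN+\la\kappa,\oK\kappa\ra\le\big\la(\oR+\oK+2c\eta\oN)b,\kappa\big\ra.
\]
Since $w\ge\frac\eta{2n}\bI$, we have $\eta|\oN b|_{L^\infty}\le2|b|_{L^\infty}$. By \eqref{e.Kinf}, the right side is thus at most $C|b|_{L^\infty}|\kappa|_{L^1}$. Using $|\kappa|_{L^1}\le C\cN^{1/2}$, we conclude that
\[
\cN\le C\eta^{-2}|b|_{L^\infty}^2,\qquad\la\kappa,\oK\kappa\ra\le C\eta^{-1}|b|_{L^\infty}^2.
\]
The first claim follows.

\emph{Step 3.} Apply Proposition~\ref{p.coercive} with $\mu$ the minimizer in \eqref{e.Psin}, so that $K(\kappa,\mu)\le\la\kappa,\oK\kappa\ra$. Together with \eqref{e.Kinf}, this yields
\[
|\pi|_*^2\le2|\oR\kappa|_*^2+2|\oK\kappa|_{L^\infty}^2\le C\big(\eta^{-5/3}+\ell^{-1}\eta^{-2}+\eta^{-1}\big)|b|_{L^\infty}^2.
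\]
As $\ell^{-1}\le\eta\le1$, the second claim follows.
\end{proof}

Let $\cU_n=n^{-1/4}\be+\cO_n$, which is open and convex in $\cH_n$. For $q\in\cU_n$ and $p,r\in\cM_n$, set
\begin{align*}
\sP^n_{t,q}(r)&=\Psi^n\big(q+t\nabla\Xi(r)\big)-t\la r,\nabla\Xi(r)\ra+t\Xi(r),\\
\mathcal B^n(p,r)&=\Xi(p)-\Xi(r)-\la\nabla\Xi(r),p-r\ra\ge0.
\end{align*}

\begin{proposition}[Solution of the regularized problem]\label{p.solution}
For $n$ large and $(t,q)\in[0,t_0]\times\cU_n$, the system \eqref{e.fixed} has a unique solution, which is smooth in $(t,q)$. Denote its second component by $p^n(t,q)$, and let $f^n(t,q)=\sP^n_{t,q}(p^n(t,q))$. Then
\begin{equation}\label{e.HJn}
\nabla_qf^n=p^n,\qquad\partial_tf^n=\Xi(p^n).
\end{equation}
For every $r\in\cM_n$ and $\tilde q\in\cU_n$,
\begin{gather}
f^n(t,q)-\sP^n_{t,q}(r)=\int_0^t\mathcal B^n\big(p^n(t-\tau,q+\tau\nabla\Xi(r)),r\big)\dd\tau\ge0,\label{e.gapn}\\
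|p^n(t,q)-p^n(t,\tilde q)|_*\le C|q-\tilde q|_{L^\infty}^{1/6}.\label{e.holdern}
\end{gather}
\end{proposition}

\begin{proof}
Fix $q$. For every solution, $q'$ lies in the compact set $q+[0,t_0]\nabla\Xi(\cM_n)\subset\cO_n$. By Proposition~\ref{p.linear} with $b=0$, the differential of $q'\mapsto q'-t\nabla\Xi(\nabla\Psi^n(q'))$ is invertible at every solution. By compactness and the implicit function theorem, the number of solutions is finite and locally constant in $t$. It equals $1$ at $t=0$, hence for all $t\in[0,t_0]$. Smoothness also follows from the implicit function theorem.

At the solution, $f^n=\Psi^n(q')+\la p,q-q'\ra+t\Xi(p)$. By \eqref{e.fixed}, this expression is stationary in $(q',p)$, which gives \eqref{e.HJn}. It follows that
\[
-\frac{\mathrm d}{\mathrm d\tau}f^n\big(t-\tau,q+\tau\nabla\Xi(r)\big)=\Xi(p^n)-\la\nabla\Xi(r),p^n\ra.
\]
Integrating over $[0,t]$ and using $f^n(0,\cdot)=\Psi^n$ gives \eqref{e.gapn}.

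To prove \eqref{e.holdern}, we may assume that $\delta=|q-\tilde q|_{L^\infty}\in(0,1]$. Differentiate \eqref{e.fixed} in $q$ and apply Proposition~\ref{p.linear} with $\eta=\max(s,n^{-1/4})$, where $s\in(0,1]$. This shows that on $s\be+\cU_n$, the derivative of $p^n(t,\cdot)$ in a direction $b$ has $|\cdot|_*$-norm at most $Cs^{-5/6}|b|_{L^\infty}$. Now follow the polygonal line through $q$, $q+\delta\be$, $\tilde q+\delta\be$ and $\tilde q$. The left side of \eqref{e.holdern} is at most
\[
C\int_0^\delta s^{-5/6}\dd s+C\delta^{-5/6}\delta\le C\delta^{1/6}.\qedhere
\]
\end{proof}

\section{Uniqueness of Parisi measures}\label{s.unique}

We say that $(q^n)$ \emph{approximates} $q\in\cQ_1$ if $q^n\in\cU_n$ and $q^n\to q$ in $L^1$. Let $\Pi_n$ be the operator that averages a path over each interval $[(k-1)/n,k/n)$. It preserves $\cQ_1$ and does not increase the $L^\infty$ norm. For instance, $\Pi_nq+2n^{-1/4}\be$ approximates $q$.

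\begin{lemma}\label{l.limit}
For every $t\in[0,t_0]$ and $q\in\cQ_1$, there is a Parisi measure $p_{t,q}$ at $(t,q)$ such that
\begin{equation}\label{e.taylor}
|f(t,q+g)-f(t,q)-\la p_{t,q},g\ra|\le C|g|_{L^\infty}^{7/6},\qquad\forall g\in\cQ_\infty.
\end{equation}
Whenever $(q^n)$ approximates $q$, we have $f^n(t,q^n)\to f(t,q)$, and $p^n(t,q^n)\to p_{t,q}$ in $L^2$.
\end{lemma}

\begin{proof}
Let $(q^n)$ approximate $q$. If $r^n\in\cM_n$ converges to $r$ in $L^2$, then $\sP^n_{t,q^n}(r^n)\to\sP_{t,q}(r)$. This follows from Lemma~\ref{l.Xi}(1) and the pointwise convergence of the $1$-Lipschitz functions $\Psi^n$.

By Helly's theorem, $\cM$ is compact in $L^2$. Along any subsequence on which $p^n(t,q^n)$ converges to some $p$, the inequality in \eqref{e.gapn} gives
\[
\sP_{t,q}(p)=\lim f^n(t,q^n)\ge\lim\sP^n_{t,q^n}(\Pi_nr)=\sP_{t,q}(r),\qquad\forall r\in\cM.
\]
So every limit point $p$ is a Parisi measure, and $f^n(t,q^n)\to f(t,q)$.

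Let $g\in\cQ_\infty$. By \eqref{e.HJn}, \eqref{e.holdern} and \eqref{e.ibp},
\[
\big|f^n(t,q^n+\Pi_ng)-f^n(t,q^n)-\la p^n(t,q^n),\Pi_ng\ra\big|\le C|g|_{L^\infty}^{7/6}.
\]
Since $(q^n+\Pi_ng)$ approximates $q+g$, every limit point $p$ satisfies \eqref{e.taylor}, and therefore \eqref{e.dir}. The span of $\cQ_\infty$ is dense in $L^2$, so at most one path satisfies \eqref{e.dir}. Thus the limit point is unique and does not depend on $(q^n)$.
\end{proof}

\begin{lemma}\label{l.holder}
The estimate \eqref{e.holder} holds.
\end{lemma}

\begin{proof}
Let $\delta=|t-t'|+|q-q'|_{L^1}$ and $\pi=p_{t,q}-p_{t',q'}$. It is immediate from \eqref{e.parisi} that $|f(t,q+g)-f(t',q'+g)|\le C\delta$ for all $g\in\cQ_\infty$. Apply \eqref{e.taylor} at both points with $g=s\,vv^*\mathbf 1_{[u,1)}$, where $s>0$ and $v\in\R^D$ is a unit vector. We get
\[
\Big|v\cdot\Big(\int_u^1\pi\Big)v\Big|\le\frac{C\delta}s+Cs^{1/6}.
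\]
Optimizing in $s$ gives $|\pi|_*\le C\delta^{1/7}$. Finally, \eqref{e.ibp} yields
\[
|\pi|_{L^2}^2=\la\pi,p_{t,q}\ra-\la\pi,p_{t',q'}\ra\le2\sqrt D\,|\pi|_*.\qedhere
\]
\end{proof}

At $q=0$, only one-sided variations of $q$ are available, so the envelope argument of \cite{CI} does not identify the maximizers. We use \eqref{e.gapn} instead.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Since $t_0$ is arbitrary, Lemma~\ref{l.limit} and its proof give the first assertion. For $p,r\in\cM$, let
\[
\mathcal B(p,r)=\int\big(\xi(p)-\xi(r)-\nabla\xi(r)\cdot(p-r)\big)\ge0.
\]
If $(q^n)$ approximates $q$ and $\tau\ge0$, then $q^n+\tau\nabla\Xi(\Pi_nr)$ approximates $q+\tau\nabla\xi(r)$. By Lemma~\ref{l.limit} and dominated convergence, \eqref{e.gapn} becomes
\begin{equation}\label{e.gap}
f(t,q)-\sP_{t,q}(r)=\int_0^t\mathcal B\big(p_{t-\tau,\,q+\tau\nabla\xi(r)},r\big)\dd\tau.
\end{equation}
The integrand is nonnegative, and it is continuous in $\tau$ by Lemma~\ref{l.holder}.

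Suppose that $t>0$ and that $r$ is a Parisi measure. Then the integrand vanishes identically, and in particular $\mathcal B(p_{t,q},r)=0$. For almost every $u$, the matrix $v=p_{t,q}(u)-r(u)$ therefore satisfies
\[
\int_0^1(1-s)\,v\cdot\nabla^2\xi(r(u)+sv)v\dd s=0.
\]
The Hessians here are positive semi-definite, so $\nabla^2\xi(r(u)+sv)v=0$ for all $s\in[0,1]$. Hence $\nabla\xi(r(u))=\nabla\xi(p_{t,q}(u))$. By right-continuity, this holds for every $u$.

Conversely, suppose that $\nabla\xi(r)=\nabla\xi(p_{t,q})$. By convexity, $\xi$ is affine on each segment $[r(u),p_{t,q}(u)]$, so $\theta(r)=\theta(p_{t,q})$. Thus $\sP_{t,q}(r)=\sP_{t,q}(p_{t,q})=f(t,q)$. If $\xi$ is strictly convex on $S^D_+$, these segments are points, and $r=p_{t,q}$.
\end{proof}

The identity \eqref{e.gap} also controls approximate maximizers.

\begin{corollary}[Quantitative uniqueness]
Suppose that $\xi$ is strongly convex on $S^D_+$, and let $t>0$. There is $c_t>0$, depending only on $D$, $\xi$ and $t$, such that for all $q\in\cQ_1$ and $r\in\cM$,
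\[
f(t,q)-\sP_{t,q}(r)\ge c_t|r-p_{t,q}|_{L^2}^{16}.
\]
\end{corollary}

\begin{proof}
Take $t_0=t$, and let $\rho=|r-p_{t,q}|_{L^2}\le2$. For $c$ small, we have $c\rho^{14}\le t$. By \eqref{e.holder}, we may also ensure that $p_{t-\tau,q+\tau\nabla\xi(r)}$ is at $L^2$ distance at least $\rho/2$ from $r$ when $\tau\le c\rho^{14}$. For these $\tau$, the integrand in \eqref{e.gap} is at least a constant times $\rho^2$.
\end{proof}

\section{Fr\'echet differentiability on the whole cone}\label{s.frechet}

\begin{proof}[Proof of Theorem~\ref{t.reg}]
The estimate \eqref{e.holder} is Lemma~\ref{l.holder}. Let $(t_s,q_s)_{s\in[0,1]}$ be the segment from $(t,q)$ to $(t',q')$ in $[0,t_0]\times\cQ_2$. Integrate \eqref{e.HJn} along approximating segments and pass to the limit with Lemma~\ref{l.limit}. This gives
\[
f(t',q')-f(t,q)=\int_0^1\Big((t'-t)\int\xi(p_{t_s,q_s})+\la p_{t_s,q_s},q'-q\ra\Big)\dd s.
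\]
By \eqref{e.holder}, replacing $p_{t_s,q_s}$ with $p_{t,q}$ changes the right side by at most
\[
C\big(|t'-t|+|q'-q|_{L^2}\big)^{15/14}.
\]
So $f$ is Fr\'echet differentiable with the stated derivative. The derivative is unique because the cone $\R_+\times\cQ_2$ spans a dense subspace of $\R\times L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.constr}]
The preceding proofs cover $\Psi=\psi_z$, and their constants do not involve $z$. It remains to check that $p_{t,q}\le z$. Let $(q^n)$ approximate $q$, and set $\tilde q^n=q^n+t\nabla\Xi(p^n(t,q^n))$. This sequence converges in $L^1$. The multiplier $\lambda^n$ that realizes $\Psi^n(\tilde q^n)$ satisfies
\[
\frac{|\lambda^n|^2}n\le\Psi(\tilde q^n)-\Psi^n(\tilde q^n)\longrightarrow0.
\]
By Proposition~\ref{p.hess}, its first-order condition is $\Sigma=z-2\lambda^n/n$. Every component of $p^n(t,q^n)$ is at most $\Sigma$, and we let $n\to\infty$.
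\end{proof}

\section{Consequence for the critical point representation}\label{s.crit}

Chen and Mourrat \cite{CM} represent the limit free energy as a critical value of
\[
\mathcal J_{t,q}(q',p)=\psi(q')+\la p,q-q'\ra+t\int\xi(p).
\]
A pair $(q',p)\in\cQ_2\times L^2$ is critical if $q'=q+t\nabla\xi(p)$ and $p=\nabla\psi(q')$. Uniqueness of this representation is shown in \cite[Section~6]{CI} under the hypotheses recalled in the introduction. Convexity of $\xi$ on $S^D_+$ is in fact enough.

\begin{corollary}[Uniqueness of the representing critical point]
For every $t\ge0$ and $q\in\cQ_2$, exactly one critical point of $\mathcal J_{t,q}$ has value $f(t,q)$. It is $(q+t\nabla\xi(p_{t,q}),p_{t,q})$.
\end{corollary}

\begin{proof}
By Theorem~\ref{t.reg}, $\nabla\psi(q')=p_{0,q'}\in\cM$. The system \eqref{e.fixed} implies
\[
p^n(t,q^n)=p^n\big(0,q^n+t\nabla\Xi(p^n(t,q^n))\big).
\]
Passing to the limit with Lemma~\ref{l.limit} shows that the stated pair is critical. At any critical point, $\mathcal J_{t,q}(q',p)=\sP_{t,q}(p)$. This equals $f(t,q)$ exactly when $p$ is a Parisi measure, as $p_{t,q}$ is. In that case $t\nabla\xi(p)=t\nabla\xi(p_{t,q})$ by Theorem~\ref{t.main}. This determines $q'$, and then $p=\nabla\psi(q')$.
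\end{proof}

\end{document}
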